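\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remarks} }{\end{trivlist}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathsf T}
\newcommand{\HH}{\mathrm H}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Kum}{A^{[[n]]}}

\begin{document}

\title{\bf Hyperk\"ahler manifolds with the homotopy type of a generalized Kummer variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, in every dimension, that a compact hyperk\"ahler manifold which is homotopy equivalent to a generalized Kummer variety is a deformation of it. In particular the homotopy type determines all of its Rozansky-Witten invariants. The proof starts from the recent theorems on the existence of Lagrangian fibrations. We control the singular fibres by playing two fibrations against each other, find a root lattice of type $A$ in the cohomology of the preimage of a line, and use its monodromy to build the abelian surface.
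\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Rozansky and Witten~\cite{rw} assign a number $b_\Gamma(X)$ to a compact hyperk\"ahler manifold $X$ of real-dimension $4n$ and a trivalent graph $\Gamma$ with $2n$ vertices. Sawon's thesis~\cite{sawon} shows that these numbers are unchanged by deformations and that they include the Chern numbers. It also shows that in real-dimension sixteen some of them are not linear combinations of Chern numbers, and it evaluates many of them on the two series of examples due to Beauville~\cite{beauville}. For the generalized Kummer variety $\Kum$ of an abelian surface $A$, and the graph made of $n$ copies of theta, the value is
$$b_{\Theta^n}(\Kum)=12^n(n+1)^{n+1}.$$

The invariants are made from the curvature tensor, and nothing in their definition says that they should all be topological. Behind this lies a more basic question: does the topology of a hyperk\"ahler manifold determine its deformation class? For K$3$ surfaces it does, by Kodaira's theorem. We answer the question for the whole generalized Kummer series.

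\begin{thm}\label{main}
Let $X$ be a compact irreducible hyperk\"ahler manifold of real-dimension $4n$, where $n\geq 2$. If $X$ is homotopy equivalent to $\Kum$, then it is deformation equivalent to $\Kum$.
\end{thm}

Combining this with the results of~\cite{sawon,hs} gives the following.

\begin{cor}
Such a manifold $X$ is diffeomorphic to $\Kum$, and $b_\Gamma(X)=b_\Gamma(\Kum)$ for every $\Gamma$. The ${\cal L}^2$-norm of the curvature of any hyperk\"ahler metric on $X$ is given by
$$\|K\|^{2n}=(48\pi^2n)^n\,\frac{(n+1)^{n+1}}{n!}\,{\rm vol}(X)^{n-1}.$$
\end{cor}

The closest earlier results concern real-dimension eight. Debarre, Huybrechts, Macr\`\i, and Voisin~\cite{dhmv} proved O'Grady's conjecture that the Hilbert scheme of two points on a K$3$ surface is determined, up to deformation, by its second cohomology. Fu, Wang, and Zheng~\cite{fwz2} showed that $b_2=23$ is already enough. They also report a preprint of Baji~\cite{baji} classifying all eight-dimensional examples with $b_2\geq 5$, which would contain the case $n=2$ of Theorem~\ref{main}. We do not use these results.

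As in~\cite{dhmv}, we deform $X$ until its Picard lattice is a hyperbolic plane, and use a Lagrangian fibration. The fibres are not principally polarized, and a priori the kernel of the polarization could have monodromy. Excluding this is the first main difficulty. The second is to find an abelian surface, since none is given. The steps are as follows (Propositions~\ref{compare}, \ref{fibres}, \ref{typeA}, and~\ref{surface} respectively):
\begin{itemize}
\item a second, rational, fibration is generically finite on the singular loci of the fibres of the first,
\item this forces the singular fibres to be irreducible, the kernel of the polarization to be constant, and the discriminant to have degree $6(n+1)$,
\item the cohomology of the preimage of a line contains the root lattice $A_{2n+1}$,
\item as the line moves in a plane, its monodromy defines a covering of degree $2n+2$ of the dual plane, and this covering is an abelian surface.
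\end{itemize}

Several ideas are borrowed. Computing the degree of the discriminant from $c_2$ is due to Sawon~\cite{sawon08}. Restriction to a general line is used by Fu, Wang, and Zheng~\cite{fwz1,fwz2}, and our primitive embedding in Proposition~\ref{lattice} follows their argument for $n=2$. Lemma~\ref{simple} is a variant of results in~\cite{varvak,fwz1}. The appearance of a Weyl group recalls the classical theory of Lefschetz pencils with finite monodromy, and the comparison with a Jacobian in Section~4 is in the spirit of Kanev's construction of Prym-Tyurin varieties~\cite{kanev}.

Section~1 contains the two topological facts we need. In Section~2 we construct and compare the fibrations. Section~3 determines the lattice attached to a line, and Section~4 builds the abelian surface and finishes the proof.

\begin{rmk}
Hyperk\"ahler manifolds are always compact and irreducible. From here on, dimensions are complex dimensions, $\sigma$ is the holomorphic symplectic form, and $q$ is the Beauville-Bogomolov form. We use freely the surjectivity of the period map, the projectivity criterion, and the fact that birational hyperk\"ahler manifolds are deformation equivalent, compatibly with the identification of their second cohomology~\cite{huybrechts}.

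The existence of Lagrangian fibrations (Theorem~\ref{syz}) and part of the description of their singular fibres are quoted from preprints of 2026, and our theorem depends on them. We say nothing here about the other known deformation types.
\end{rmk}

\section{The topology of generalized Kummer varieties}

\subsection{Cohomology in degrees two and three}

Recall that $\Kum$ is a fibre of the sum map from the Hilbert scheme $A^{[n+1]}$ to $A$. We have an orthogonal decomposition
$$\HH^2(\Kum,\Z)=\HH^2(A,\Z)\oplus\Z\xi,$$
where $2\xi$ is the divisor of non-reduced subschemes. The form $q$ is the intersection form on the first summand, $q(\xi)=-2(n+1)$, and
\begin{equation}\label{fujiki}
\int\alpha^{2n}=(n+1)\frac{(2n)!}{2^nn!}\,q(\alpha)^n.
\end{equation}
Choose an oriented basis $x_1,\ldots,x_4$ of $\HH^1(A,\Z)$ and put $l=x_1x_2$, $m=x_3x_4$. These span a hyperbolic plane $U$. Its orthogonal complement $\TT$ has rank five, and $\TT^\vee/\TT$ is cyclic of order $2n+2$.

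O'Grady~\cite[Sections 2 and 3]{ogrady} computed the integral third cohomology and its products. Modulo torsion it is $\HH^3(A,\Z)\oplus\HH^1(A,\Z)$, and we identify the first summand with $\HH_1(A,\Z)$. There is a constant $c\neq0$ such that for $\alpha\in\HH^2(A,\Z)$
$$\int(u+y)(u'+y')\,\alpha^{2n-3}=c\,q(\alpha)^{n-2}\,\psi_\alpha(u+y,u'+y'),$$
where
$$\psi_\alpha(u+y,u'+y')=\alpha(u,u')\pm(n+1)\int_A\alpha yy'.$$

\begin{lem}\label{noreflection}
No automorphism of the ring $\HH^*(\Kum,\Z)/{\rm torsion}$ interchanges $l$ and $m$ while fixing $\TT$ pointwise.
\end{lem}
\begin{prf}
Such an automorphism preserves $q$ and the orientation. It therefore carries the three forms $\psi_\alpha$ with $\alpha=x_1x_2,\ x_1x_3,\ x_2x_3$ to the three with $\alpha=x_3x_4,\ x_1x_3,\ x_2x_3$. Reduce modulo a prime dividing $n+1$. Then $\psi_\alpha$ vanishes on the four-dimensional summand coming from $\HH^1(A)$, and is the two-form $\alpha$ on $\HH_1(A)$. The common radical of the first triple has dimension five, and that of the second has dimension four.
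\end{prf}

\subsection{A Stiefel-Whitney class}

\begin{lem}\label{w4}
If $j:\C\PP^2\rightarrow\Kum$ is a continuous map with $j^*\xi=0$, then $j^*w_4(\Kum)=0$.
\end{lem}
\begin{prf}
Let $I$ be the universal ideal sheaf on $A\times\Kum$ and $\pi$ the projection to the second factor. In K-theory the tangent bundle is $-\pi_!(I^\vee\otimes I)$ plus a trivial bundle~\cite[Proposition 2.2]{egl}. Let $h$ be the hyperplane class and $s=[\OO(1)]-1$, and write
$$(1\times j)^*[I]=v+ws+w's^2,\qquad v,w,w'\in K^0(A).$$
The Euler form $\chi$ on $K^0(A)$ is symmetric and even, and we find
$$j^*c_2=-j^*ch_2=\big(\chi(v,w)+2\chi(v,w')-\chi(w,w)\big)h^2.$$
Now $v$ is the class of an ideal of $n+1$ points, and $w$ has rank zero because $c_1(I)=0$. So $\chi(v,w)=\chi(\OO_A,w)$, which is the degree of $j^*c_1(\pi_!I)=j^*\xi$. Hence $j^*c_2$ is even.
\end{prf}

From now on $X$ is a hyperk\"ahler manifold homotopy equivalent to $\Kum$, and we identify their cohomology rings. The Fujiki relation determines $q$ up to sign, and the signature $(3,4)$ fixes the sign, so~(\ref{fujiki}) holds on $X$. Stiefel-Whitney classes are homotopy invariants, so both lemmas hold on $X$ too. These are the only ways in which we use the hypothesis.

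\section{Two Lagrangian fibrations}

\subsection{Choosing the complex structure}

Deform $X$ so that ${\rm Pic}(X)=U$. Then $X$ is projective, and $\TT_\Q$ is an irreducible Hodge structure. After changing both signs we may assume that $l+m$ lies in the positive cone. Let $L$ and $M$ be the line bundles with classes $l$ and $m$.

The reflection in a prime exceptional divisor is an integral monodromy operator~\cite{markman}. The only integral reflection of $U$ in a negative vector interchanges $l$ and $m$, so by Lemma~\ref{noreflection} there are no prime exceptional divisors. The positive cone is therefore covered by the nef cones of the birational models of $X$~\cite{markman11}. The walls are orthogonal to classes of bounded negative square~\cite{av}, and $U$ contains only finitely many such classes. After replacing $X$ by a birational model we have a chain of flops
$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_r=X',$$
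possibly empty, with $L$ nef on $X$ and $M$ nef on $X'$.

\begin{thm}\label{syz}
Let $L$ be a nef line bundle on a projective hyperk\"ahler manifold of dimension $2n$, whose class is primitive and isotropic. Then $L=f^*\OO(1)$ for a Lagrangian fibration $f$ with base $\PP^n$.
\end{thm}

Semiampleness is proved in~\cite{oa1,em}, the base is identified in~\cite{oa2}, and the primitivity of $f^*\OO(1)$ is in~\cite{kv,kos}. We obtain fibrations
$$f:X\rightarrow B=\PP^n\qquad\mbox{and}\qquad g:X'\rightarrow B'=\PP^n$$
defined by $L$ and $M$. Let $X^\flat\subset X$ be the open set on which every flop in the chain is an isomorphism. Then $g$ is defined on $X^\flat$ by the $(n+1)$-dimensional space $\HH^0(X,M)$.

\begin{lem}\label{flops}
The complement of $X^\flat$ has codimension at least three, and its components are coisotropic.
\end{lem}
\begin{prf}
Each component is, generically, a component of the exceptional locus of a small contraction of some $X_i$. These are coisotropic by Wierzba's theorem~\cite{wierzba}. If one has codimension two, then the general transversal slice to the contraction has dimension four~\cite{kaledin}, and is the contraction of the zero section of $T^*\PP^2$ by~\cite{ww}. We get a plane in $X_i$ on which the tangent bundle has total Chern class $(1-h^2)^3$, so $w_4$ does not vanish on it. But $\xi$ is orthogonal to the Picard group, so it vanishes on every curve. This contradicts Lemma~\ref{w4}.
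\end{prf}

\subsection{The fibres}

Everything in this subsection applies equally to $g$. We recall from Matsushita~\cite{matsushita} that $f$ is flat, that $R^if_*\OO_X=\Omega^i_B$, and that the restriction of $\HH^2(X)$ to a smooth fibre has rank one. A covector $\eta\in T_b^*B$ defines a Hamiltonian vector field $v_\eta$ along the fibre $X_b$.

Let $\Delta$ be the discriminant, $B^\circ$ its complement, and $\Lambda$ the local system $\HH_1(X_b,\Z)$ on $B^\circ$. The bundle $M$ is $f$-ample, and defines an alternating form $\theta$ on $\Lambda$. By~(\ref{fujiki}) we have $\int l^nm^n=(n+1)!$, so $\theta$ has Pfaffian $n+1$. We use $\theta$ to regard both $\Lambda$ and $\Lambda^\vee=\HH^1(X_b,\Z)$ as lattices in one rational local system $\V$.

A prime divisor which does not dominate $B$ has class a multiple of $l$, so it is the pull-back of a divisor of $B$. Hence $f^*D$ is reduced and irreducible for every prime divisor $D\subset B$. The decomposition theorem now gives
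\begin{equation}\label{ih1}
\IH^1(B,\V)=\TT_\Q.
\end{equation}

Let $F$ be the fibre over a general point $b$ of a component of $\Delta$. It is reduced, so it has type I, II, III, or IV in the classification of Hwang-Oguiso and Kim~\cite{ho,kim} (see also~\cite[Corollary 1.2]{kos}). We need the following parts of that description.
\begin{itemize}
\item[(a)] Each connected component $Y_b$ of the singular locus of $F$ is an abelian variety of dimension $n-1$, and an orbit of the fields $v_\eta$. As $b$ varies these sweep out a subvariety $Y$ of codimension two in $X$, which is smooth and symplectic along $Y_b$. Transversally to $Y_b$, the fibre has a node, cusp, tacnode, or ordinary triple point.
\item[(b)] The normalization of each component of $F$ is a $\PP^1$-bundle over an abelian variety. The preimage of the singular locus consists of two disjoint sections in the nodal case and one section otherwise. These have numerically trivial normal bundles, and are \'etale over the singular locus.
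\item[(c)] The local monodromy $\tau$ has ${\rm rank}(\tau-1)\leq2$, and $-1$ is not an eigenvalue.
\end{itemize}

\begin{lem}\label{simple}
The fibration is not isotrivial, and its very general fibre is a simple abelian variety.
\end{lem}
\begin{prf}
If it were isotrivial, $\V_\C$ would be the sum of two complex conjugate local systems. Then $\IH^1(B,\V)$ would have even dimension, contrary to~(\ref{ih1}).

The monodromy permutes the isotypic factors of a very general fibre. Suppose a local monodromy permutes $k\geq2$ of them cyclically. Its spectrum on their sum, which has rank at least $2k$, is invariant under the $k$th roots of unity. At most two eigenvalues differ from $1$, so $k=2$ and $-1$ is an eigenvalue, contradicting (c). Thus each factor is invariant. There is only one invariant class in $\HH^2(X_b,\Q)$ up to scale, so there is a single isotypic factor.

Identify $T_bB$ with $\HH^{1,0}(X_b)$ using $\sigma$. The derivative of the period map is then a totally symmetric cubic form $C$~\cite{dm}. If the fibre is not simple, split it locally, up to isogeny, as an orthogonal product $A_1\times A_2$ with $A_1$ simple. The form $C$ vanishes when two of its arguments lie in different summands. So $A_2$ is constant to first order in the directions $\HH^{1,0}(A_1)$. Since $A_2$ contains a factor isogenous to $A_1$, the same holds for $A_1$. These directions span $T_bB$ as $A_1$ varies, so $C=0$, a contradiction.
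\end{prf}

\subsection{Comparing the fibrations}

\begin{lem}\label{isotropic}
Let $Z\subset X$ be an irreducible isotropic subvariety meeting $X^\flat$. Suppose that the fibre $F'$ of $g$ through a very general point of $Z$ is a simple abelian variety. Then $g|_Z$ is either constant or generically finite onto its image.
\end{lem}
\begin{prf}
Let $b'$ be the image of that point and $S$ the component of the fibre of $g|_Z$ through it. Hamiltonian fields identify every tangent space of $F'$ with $T^*_{b'}B'$. If the field of $\eta$ is tangent to $S$ at a general point, then it is $\sigma$-orthogonal to $Z$ there, so $\eta$ is conormal to $g(Z)$. Thus this conormal space contains all the tangent spaces of $S$, and hence the Lie algebra of the abelian subvariety generated by $S-S$. If $\dim S>0$ this subvariety is $F'$, and $g(Z)$ is a point.
\end{prf}

\begin{prp}\label{compare}
The bundle $f_*M$ is trivial of rank $n+1$. For each $Y_b$ as in (a), the map $g$ is generically finite on $Y_b$, and therefore $\chi(Y_b,M)\geq n$.
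\end{prp}
\begin{prf}
By Kodaira vanishing the higher direct images of $M$ vanish, and $f_*M$ is a bundle of rank $n+1$. Let $D$ be either $B$ or a prime divisor of $B$. Then $f^{-1}(D)$ dominates $B'$, because a divisor which does not has class proportional to $m$. Let $Z$ be a component of the fibre over a very general point of $D$. The map $g$ is not constant on $Z$: if $D$ is a divisor this follows by counting dimensions, and if $D=B$ it follows because $l$ and $m$ are not proportional. By Lemmas~\ref{simple} and~\ref{isotropic}, $Z$ dominates $B'$, so no non-zero section of $M$ vanishes on it. Hence
$$\HH^0(X,M)\otimes\OO_B\rightarrow f_*M$$
is an isomorphism in codimension one, and therefore everywhere.

By Lemma~\ref{flops}, $Y$ meets $X^\flat$. If $Y$ dominates $B'$, then $g$ cannot be constant on the members of the $(n-1)$-dimensional family $Y_b$, and Lemma~\ref{isotropic} gives the result.

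Suppose that $Y$ does not dominate $B'$. The general fibre $Q$ of $g|_Y$ is isotropic of dimension at least $n-1$, so it is Lagrangian in $Y$. At a general point of $Y$, the field $v_\eta$ is tangent to $Q$ exactly when it is $\sigma$-orthogonal to $Q$, that is, when $\eta$ is conormal to $f(Q)$ at $b$. This condition is constant along $Q\cap Y_b$. So the general fibres of $g|_{Y_b}$ have as components the translates of an abelian subvariety $P$ of $Y_b$.

Assume $\dim P>0$. Since $M$ is ample on $P$ and $g$ is constant on its general translate, the base locus of $|M|$ meets that translate in a divisor. Hence the base locus contains a divisor $Z$ of $Y$ which dominates our component of $\Delta$. By Lemma~\ref{flops}, $Z$ is a component of the complement of $X^\flat$, and is coisotropic in $X$. But at a general point of $Z$ its tangent space lies in the proper symplectic subspace $TY$, and such a subspace is never coisotropic. So $P=0$.

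Finally, a generically finite map on a variety of dimension $n-1$ needs at least $n$ sections, and $h^0=\chi$ for an ample bundle on an abelian variety.
\end{prf}

\subsection{Singular fibres and the discriminant}

\begin{prp}\label{fibres}
Each fibre $F$ as above is irreducible, with either nodes or cusps along a single $Y_b$. There is a sublattice $\phi\subset\Lambda$ with $(\tau-1)\Lambda=(\tau-1)\Lambda^\vee=\phi$, of one of two kinds.
\begin{itemize}
\item Nodes: $\phi=\Z\delta$, where $\theta(\Lambda,\delta)=\Z$ and $\tau v=v\pm\theta(v,\delta)\delta$.
\item Cusps: $\phi$ is unimodular of rank two, $\tau^2-\tau+1=0$ on $\phi$, and $\tau=1$ on $\phi^\perp$.
\end{itemize}
The local system $G=\Lambda^\vee/\Lambda$ is constant. On a general line $\ell\subset B$, the sum of the ranks of $\phi$ over the points of $\ell\cap\Delta$ is $6(n+1)$.
\end{prp}
\begin{prf}
Take a component of $F$, and a section as in (b), of degree $k$ over some $Y_b$. If $M$ has degree $s$ on the ruling, then the degree of $M^n$ on this component is $n!\,sk\,\chi(Y_b,M)$. These degrees add up to $n!(n+1)$. Since $\chi(Y_b,M)\geq n$ and $2n>n+1$, there is only one component, $s=k=1$, and $\chi(Y_b,M)=n+1$. By (b) the singular locus is connected, and if the singularity is not a node it has one branch, so it is a cusp.

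Let $\phi$ be the first homology of the transversal Milnor fibre. We recall how it sits in $\Lambda$ (see~\cite{kim}, and~\cite[Lemmas 2.3 and 2.4]{fwz2} for $n=2$). For a node, $\phi$ is spanned by a primitive vector $\delta$, and $\tau-1=\delta\otimes\delta^*$ with $\delta^*$ primitive in the dual lattice. Since $\tau$ preserves $\theta$, we have $\theta(\cdot,\delta)=\pm e\delta^*$ for a positive integer $e$. The polarized lattice of $Y_b$ is $\delta^\perp/\delta$, so comparing Pfaffians gives $n+1=e\,\chi(Y_b,M)$, and $e=1$. For a cusp, $\Lambda$ is the orthogonal sum of $\phi$ and the polarized lattice of $Y_b$, and $\tau$ has order six on the first and is trivial on the second. Comparing Pfaffians shows that $\phi$ is unimodular. In both cases $(\tau-1)\Lambda^\vee=\phi\subset\Lambda$. The local monodromies generate $\pi_1(B^\circ)$, so $G$ is constant.

Let $d$ be the sum in the statement and $X_\ell=f^{-1}(\ell)$. On $X_\ell$ the complex
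$$f^*\Omega^1_B\rightarrow T_X\rightarrow f^*T_B$$
is exact away from the $Y_b$. Transversally to $Y_b$ it is the Koszul complex of the partial derivatives, whose cokernel has length equal to the rank of $\phi$. As $l^2=0$ on $X_\ell$, taking Chern characters gives
$$\int_Xc_2\,l^{n-1}m^{n-1}=d\,(n-1)!\,(n+1).$$
On the other hand, Proposition~\ref{compare} gives
$$\chi(X,M\otimes L^t)=(n+1)\binom{t+n}{n}.$$
By the Fujiki relations, the Todd class of degree $2j$ contributes a multiple of $t^{n-j}$ to the left hand side. The coefficient of $t^{n-1}$ therefore says
$$\frac{1}{12\,(n-1)!^2}\int_Xc_2\,l^{n-1}m^{n-1}=\frac{(n+1)^2}{2\,(n-1)!},$$
and so $d=6(n+1)$.
\end{prf}

It follows that $\V$ is irreducible over $\Q$. Indeed it is semisimple, and $\theta$ is its only invariant two-form up to scale. If it were reducible it would thus be of the form $\V_1\oplus\V_1^*$. Then $\tau-1$ would have even rank and each eigenvalue of $\tau$ would have even multiplicity, which excludes both kinds of singular fibre.

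\section{The lattice of a line}

\subsection{A unimodular lattice}

Let $\ell$ be a line transversal to $\Delta$, and $\ell^\circ=\ell\cap B^\circ$. We write $j_*$ for the direct image from the complement of the discriminant. Define
$$H_\ell=\HH^1(\ell,j_*\Lambda^\vee),$$
with the symmetric form given by the cup product and $\theta$. Rationally, and for general $\ell$, it is a subquotient of $\HH^2(X_\ell)$. We choose the sign of the form so that it is
\begin{equation}\label{form}
\frac{1}{(n+1)(n-1)!}\int_{X_\ell}xy\,m^{n-1}.
\end{equation}

\begin{prp}\label{lattice}
The group $H_\ell$ is a unimodular lattice of rank $2n+6$, and it contains $\TT$ as a primitive sublattice. Moreover $\HH^2(\ell,j_*\Lambda)=0$.
\end{prp}
\begin{prf}
Remove from $B$ a closed subset of codimension two, to get an open set $B_1$ over which all the singular fibres are as in Proposition~\ref{fibres}. This does not change the cohomology of $B$ or of $X$ in degrees at most two. With coefficients in $\Z$ or $\F_p$, the vanishing cycle sequence for a singular fibre $F$ and a nearby fibre $F_t$ is
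$$0\rightarrow\HH^1(F)\rightarrow\HH^1(F_t)\rightarrow\phi^*\rightarrow\HH^2(F)\rightarrow\HH^2(F_t).$$
The map to the dual $\phi^*$ is onto, since $\phi$ is primitive. Hence over $B_1$ the sheaf $R^1f_*$ is $j_*$ of its restriction to $B^\circ$, and $R^2f_*$ has no sections supported on $\Delta$.

Since $X$ is simply connected and $l$ is primitive, the Leray spectral sequence with coefficients in $\F_p$ shows that $\Lambda^\vee/p$ has no invariants. The map $\pi_1(\ell^\circ)\rightarrow\pi_1(B^\circ)$ is onto, so $H_\ell$ is torsion-free. Dually, $\Lambda$ has no coinvariants, which says that $\HH^2(\ell,j_*\Lambda)=0$. The Euler characteristic of $j_*\V$ gives the rank as $6(n+1)-4n$.

The local coinvariants $\Lambda/\phi$ and $\Lambda^\vee/\phi$ are torsion-free, so $j_*\Lambda$ and $j_*\Lambda^\vee$ are Verdier dual. Thus $H_\ell$ is the dual of $\HH^1(\ell,j_*\Lambda)$. Because $(\tau-1)\Lambda^\vee=(\tau-1)\Lambda$, the sequence
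$$0\rightarrow j_*\Lambda\rightarrow j_*\Lambda^\vee\rightarrow G\rightarrow0$$
is exact, with $G$ a constant sheaf on $\ell$. So $\HH^1(\ell,j_*\Lambda)\rightarrow H_\ell$ is onto with finite kernel, and $H_\ell$ is unimodular.

A class $\alpha\in\TT$ vanishes on the smooth fibres, and hence on all fibres over $B_1$. It therefore defines an element of $\HH^1(B_1,j_*\Lambda^\vee)$, which we restrict to $\ell$. By~(\ref{fujiki}) and~(\ref{form}) this map is an isometry. Suppose the image of $\alpha$ is divisible by a prime $p$. The restriction maps
$$\HH^1(B_1,R^1f_*\F_p)\rightarrow\HH^1(B^\circ,\Lambda^\vee/p)\rightarrow\HH^1(\ell^\circ,\Lambda^\vee/p)$$
are injective. So modulo $p$ the class $\alpha$ comes from $B_1$, and is a multiple of $l$. Since $\HH^2(X,\Z)=U\oplus\TT$, this means $\alpha\in p\TT$.
\end{prf}

Let $R$ be the orthogonal complement of $\TT$ in $H_\ell$. It has rank $2n+1$, and $R^\vee/R\cong\TT^\vee/\TT$ is cyclic of order $2n+2$. The formula for $R^if_*\OO_X$ gives
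$$\HH^2(X_\ell,\OO)=\HH^1(\ell,\Omega^1_B|_\ell)\oplus\HH^0(\ell,\Omega^2_B|_\ell)=\C,$$
and this is accounted for by $\TT$. So $R$ has Hodge type $(1,1)$. Its lifts to $\HH^2(X_\ell)$ have zero product with $l$, so in~(\ref{form}) we may replace $m$ by an ample class $m+tl$. By the Hodge index theorem, $R$ is negative definite.

As $\ell$ varies, $R$ is therefore a local system with finite monodromy. The monodromy fixes $\TT$ and preserves $H_\ell$, so it acts trivially on $R^\vee/R$.

\subsection{The Radon transform}

Fix a general plane $\Pi\subset B$, and let $W$ be the monodromy group of $R$ as $\ell$ varies in the dual plane $\Pi^\vee$. Let $I\subset\Pi\times\Pi^\vee$ be the incidence variety, with projections $p_1$ and $p_2$. We normalize intersection complexes to start in degree zero.

We use Brylinski's theorem~\cite{brylinski} on the functor $Rp_{2*}p_1^*$. Suitably shifted, it takes a perverse sheaf to a perverse sheaf up to constant sheaves, and it is an equivalence between the categories of perverse sheaves modulo constant ones. Apply it to the simple object $\IC(\V)$. By the decomposition theorem, the result is a sum of shifted constant sheaves and one non-constant simple object. Its generic stalk is $H_\ell\otimes\Q$, placed in degree one. The invariant part of this stalk is $\IH^1(I,\V)=\IH^1(\Pi,\V)$, which is $\TT_\Q$ by~(\ref{ih1}) and the Lefschetz hyperplane theorem. We conclude that $W$ {\em acts irreducibly on $R_\Q$}, and that
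\begin{equation}\label{radon}
Rp_{2*}p_1^*\IC(\V)\cong\big(\IC(R_\Q)\oplus\TT_\Q\big)[-1].
\end{equation}
By Saito's theory~\cite{saito} this is compatible with Hodge structures, where $R$ has type $(1,1)$.

\subsection{Roots}

A one-cycle on $\ell^\circ$ with coefficients in $\Lambda$ defines a class in $H_\ell$, and up to sign the form on such classes is the intersection form. Here is a supply of cycles. Take two disjoint discs in $\ell$ joined by an arc. Suppose that, after transport along the arc, both boundary monodromies send some $w\in\Lambda$ to $w+v$, where $\theta(w,v)=\pm1$. Give the two boundary circles the coefficients $w$ and $-w$, and the arc the coefficient $v$. The result is a cycle, which we call a {\em dumbbell\/}. A parallel copy crosses it once at each end of the arc, and a half-turn interchanges the two crossings, so its self-intersection is $\pm2$.

For both kinds of singular fibre there is such a $w$ for the monodromy $\tau$. For a node take $\theta(w,\delta)=1$, and for a cusp take a generator of $\phi$ over $\Z[\tau]$.

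\begin{lem}\label{root}
The lattice $R$ contains a vector of square $-2$.
\end{lem}
\begin{prf}
Suppose first that $\Delta\cap\Pi$ has a component which is not a line. A line close to a general tangent line of it meets it in two nearby points, inside a small ball, and these have the same monodromy. They give a dumbbell contained in the ball. The classes in $\TT$ extend over $B_1$, so they vanish on the ball, and the dumbbell lies in $R$.

Now suppose that $\Delta\cap\Pi$ is a union of lines, and that $R$ has no vector of square $-2$. We will show that $W$ is abelian. This is a contradiction, because an irreducible rational representation of a finite abelian group has dimension one or even dimension.

The local system $R$ is defined away from the lines $p^\vee\subset\Pi^\vee$ dual to the singular points $p$ of $\Delta\cap\Pi$. It is enough to show that the local fundamental group $\pi$ at each multiple point of this arrangement has abelian image in $W$. For then the meridian of $p^\vee$ commutes with the image of the fundamental group of a tubular neighbourhood of $p^\vee$, with the arrangement removed. That neighbourhood contains a general line, so the image is all of $W$; and the meridians generate $W$.

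A multiple point is a line $\ell_0\subset\Pi$ through singular points $p_1,\ldots,p_k$. Choose coordinates $(u,z)$ with $\ell_0=\{z=0\}$ and $p_i=(u_i,0)$. A nearby line $\ell$ is $z=\alpha+\beta u$, and it meets $\ell_0$ in a point $x$. Let $D_i\subset\ell$ be the disc $|u-u_i|<\epsilon$, and let $\ell^*$ be the complement of these discs. Every element of $\pi$ is represented by a loop along which $x$ stays in $\ell^*$. By the Mayer-Vietoris sequence, each irreducible constituent of the $\pi$-module $H_\ell\otimes\C$ occurs in one of
$$\HH^1(D_i,j_*\V_\C),\qquad\HH^0(\partial D_i,\V_\C),\qquad\HH^1(\ell^*,j_*\V_\C).$$
Since $W$ is finite, it suffices to show that all constituents of these have dimension one.

On the first two, $\pi$ acts through the winding number of $\alpha+\beta u_i$, as we see by shrinking the slope of $D_i$ to zero. Their constituents therefore have dimension one. The piece $\ell^*$ lies in a fixed tube $N$ around the corresponding piece of $\ell_0$. If $\ell_0\not\subset\Delta$, then $\pi$ acts trivially on the third group. If $\ell_0\subset\Delta$, then $\phi$ is a local subsystem on $N\setminus\ell_0$, and there are two cases.

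In the nodal case the graded pieces of the filtration $\phi\subset\phi^\perp\subset\Lambda$ extend to local systems on $N$, and $\pi$ acts trivially on their cohomology over $\ell^*$. The graded pieces of $j_*\V_\C$ differ from these only by a one-dimensional stalk at $x$, so we are done.

In the cuspidal case $\Lambda=\phi\oplus\phi^\perp$, and $\phi^\perp$ extends to $N$. The monodromy of $\phi$ commutes with $\tau$, so it consists of powers of $\tau$. Let it be $\tau^{k_i}$ around $D_i$, with $0\leq k_i\leq5$, and let $e$ be the number of non-zero $k_i$. Write $\phi\otimes\C=\chi\oplus\bar\chi$, where $\chi$ is a rank one local system on a punctured sphere with monodromy $\exp(2\pi i/6)$ at $x$. Apart from one-dimensional boundary terms, the constituents which remain are those of $\HH^1(\PP^1,j_*\chi)$ and its conjugate. These spaces have dimension $e-1$, so we are done if $e\leq2$.

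Let $e\geq3$. Rotating $(\alpha,\beta)$ by a phase fixes $x$, and acts as $\tau^{\pm1}$ on the cycles of $\ell^*\setminus x$ with coefficients in $\phi$. Their classes are therefore orthogonal to the invariant sublattice $\TT$, and lie in $R$. So the Hermitian form on $\HH^1(\PP^1,j_*\chi)$ is definite. By Deligne and Mostow~\cite[Corollary 2.21]{demo} its signature is, in some order,
$$\Big(\frac16+\sum_{k_i\neq0}\frac{k_i}{6}-1,\ \ \frac56+\sum_{k_i\neq0}\frac{6-k_i}{6}-1\Big).$$
The second entry is positive, so $\sum k_i=5$. As $e\geq3$, some $k_i$ equals $1$. Then $x$ and $D_i$ give a dumbbell with coefficients in $\phi$. It lies in $R$, contrary to our assumption.
\end{prf}

\begin{prp}\label{typeA}
With the sign of its form reversed, $R$ is the root lattice $A_{2n+1}$. The monodromy acts through the symmetric group on $2n+2$ letters, and $W$ is transitive on them.
\end{prp}
\begin{prf}
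The vectors of square $-2$ form a non-empty simply-laced root system. Since $R_\Q$ is irreducible, they span it, and $W$ permutes the irreducible components of the root system transitively. Let these have rank $k$. The group $R^\vee/R$ is a subquotient of the weight lattice modulo the root lattice. The latter has exponent at most $k+1$, with equality only in type $A_k$. Hence $2n+2\leq k+1$. So $k=2n+1$ and the root system is $A_{2n+1}$. Comparing discriminants shows that the roots generate $R$.

The automorphism group of this lattice is the product of the symmetric group and $\pm1$. The second factor is excluded by the trivial action on $R^\vee/R$. Finally, $W$ is transitive because it has no invariants in $R$.
\end{prf}

\section{The abelian surface}

\subsection{Covering the dual plane}

Proposition~\ref{typeA} defines a covering of degree $2n+2$ of the space of lines transversal to $\Delta$. The direct image of the constant sheaf $\Z$ contains $R$ as the kernel of the trace. The restriction of this covering to the lines in $\Pi$ is connected. Extend it to a normal surface finite over $\Pi^\vee$, and let $S'$ be a resolution. Let $H$ be the pull-back of $\OO(1)$, so $H^2=2n+2$. A general point $b\in\Pi$ defines a line $P\subset\Pi^\vee$, whose preimage is a smooth curve $C_b\in|H|$.

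\begin{prp}\label{surface}
The minimal model $S$ of $S'$ is an abelian surface of Picard number one, and $H$ is the pull-back of a primitive ample class on $S$. For general $b\in\Pi$ there is an isomorphism of polarized integral Hodge structures
$$\Lambda_b\cong\ker\big(\HH_1(C_b,\Z)\rightarrow\HH_1(S,\Z)\big),$$
compatible with the monodromy in $b$.
\end{prp}
\begin{prf}
We suppress Tate twists. Take cohomology in~(\ref{radon}), and use the fact that $I$ is a $\PP^1$-bundle over $\Pi$. Since $\IH^3(\Pi,\V)\cong\IH^1(\Pi,\V)=\TT_\Q$, we get
$$\IH^1(\Pi^\vee,R_\Q)=\IH^2(\Pi,\V)\qquad\mbox{and}\qquad\IH^2(\Pi^\vee,R_\Q)\cong\TT_\Q.$$
The first group is $\HH^1(S',\Q)$. The second differs from $\HH^2(S',\Q)$ by algebraic classes. So $p_g(S')=1$, and the transcendental lattice of $S'$ has rank five.

Next restrict~(\ref{radon}) to $P$. The surface $\tilde\Pi=p_2^{-1}(P)$ is the blow-up of $\Pi$ at $b$; let $E$ be the exceptional curve. We obtain
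\begin{equation}\label{pencil}
\HH^1(C_b,\Q)=\HH^1(P,j_*R_\Q)=\IH^2(\tilde\Pi,\V)=\HH^1(S',\Q)\oplus\V_b\cdot[E].
\end{equation}
The last sum is orthogonal. The identifications respect the pairings up to sign, because the duality pairing on an intersection complex is determined by its generic stalk. As $E^2=-1$, the map
$$\kappa:\V_b\rightarrow\HH^1(C_b,\Q),\qquad v\mapsto v\cdot[E]$$
is an isometry up to sign. It is also a morphism of Hodge structures, so it respects the polarizations.

Let $h$ be the irregularity of $S'$. By~(\ref{pencil}) the curve $C_b$ has genus $n+h$, and adjunction gives $K_{S'}\cdot H=2h-4$. Since $p_g=1$, both this number and $\chi(\OO_{S'})=2-h$ are non-negative. So $h=2$ and $K_{S'}\cdot H=0$. The class $H$ is nef and big, so it is trivial on the exceptional curves of $S'\rightarrow S$, and $K_S$ is numerically trivial by the Hodge index theorem. Thus $S$ is an abelian surface, its Picard number is $6-5=1$, and $H$ descends to it.

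We now show that $\kappa(\Lambda_b)$ is integral. Let $P^\circ\subset P$ be the set of lines transversal to $\Delta$. For $v\in\Lambda_b$, the class $v\cdot[E]$ is defined with coefficients in $j_*\Lambda$. It vanishes on each line $\ell$, because $\HH^2(\ell,j_*\Lambda)=0$. It therefore gives an integral class in $\HH^1(P^\circ,H_\ell)$. Consider the exact sequence of local systems
$$0\rightarrow R\rightarrow H_\ell\rightarrow\TT^\vee\rightarrow0.$$
The image of our class in $\HH^1(P^\circ,\TT^\vee)$ vanishes rationally, since the class extends to $P$ and $\HH^1(P,\TT_\Q)=0$. That group is torsion-free, so the class comes from $\HH^1(P^\circ,R)$. Hence $\kappa(v)$ is integral on the preimage of $P^\circ$ in $C_b$, and so on $C_b$.

Thus $\kappa(\Lambda_b)$ lies in the orthogonal complement of $\HH^1(S,\Z)$ in $\HH^1(C_b,\Z)$. By Poincar\'e duality this complement is the kernel in the statement. The sublattice $\HH^1(S,\Z)$ is primitive, with Pfaffian $H^2/2=n+1$, so its complement also has Pfaffian $n+1$. The same is true of $\Lambda_b$, and the inclusion is an equality.

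Finally write $H=kH_0$ with $H_0$ primitive. A general line $\ell\subset\Pi$ is a pencil in $|H|$. A class in $H_0^\perp\subset\HH^2(S,\Z)$ vanishes on every member of the pencil. The Leray spectral sequence, followed by the projection $\HH^1(C_b,\Z)\rightarrow\Lambda_b^\vee$, sends it to $H_\ell$. This map is an isometry, since the constant summand $\HH^1(S,\Q)$ has no first cohomology over $\ell$. Its image is monodromy invariant, so it lies in $\TT$. Hence the discriminant $2n+2$ of $\TT$ divides the discriminant $(2n+2)/k^2$ of $H_0^\perp$, and $k=1$.
\end{prf}

\subsection{From planes to the whole base}

The linear system $|H|$ has dimension $n$. Let $\Lambda_S$ denote the local system of kernels in Proposition~\ref{surface}, defined over the smooth curves of $|H|$. So far we have, for each general plane $\Pi$, a pair $(S,H)$ and a linear embedding $\iota_\Pi:\Pi\rightarrow|H|$ with $\iota_\Pi^*\Lambda_S\cong\Lambda$.

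\begin{prp}\label{base}
There is a pair $(S,H)$ and an isomorphism $B\cong|H|$ under which $\Lambda\cong\Lambda_S$, as polarized variations of Hodge structure over a Zariski open set.
\end{prp}
\begin{prf}
If $n=2$ there is nothing to prove. In general the pairs $(S,H)$ form an algebraic family over an open set of planes. Their rational transcendental Hodge structure is always $\TT_\Q$, which leaves countably many isomorphism classes. The family is therefore isotrivial. Since ${\rm Aut}(S,H)$ is finite, it becomes trivial over an irreducible finite cover $\cal Y$ of an open set of planes. We obtain a rational map
$$\iota:\{(b,\Pi)\in B\times{\cal Y}\mid b\in\Pi\}\dashrightarrow|H|.$$

Fix a general $b$. The Jacobian of the curve $\iota(b,\Pi)$ is isogenous to $X_b\times S$, so by the Torelli theorem there are countably many possibilities for this curve. Its map to $S$ is determined up to translation by a homomorphism from its Jacobian, and only finitely many translates lie in $|H|$. So $\iota(b,\Pi)$ is locally constant in $\Pi$.

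Hence $\iota$ factors through an irreducible variety $\tilde B$, generically finite over $B$, to which every general plane lifts. The preimage of a general plane in $\tilde B$ is irreducible by Bertini's theorem, so $\tilde B\rightarrow B$ is birational. We get a rational map $\iota:B\dashrightarrow|H|$ which is linear on general planes, and is therefore given by linear forms.

The local systems $\Lambda$ and $\iota^*\Lambda_S$ are isomorphic on a general plane. By the Lefschetz theorem for fundamental groups the isomorphism extends to a Zariski open set of $B$, and by the theorem of the fixed part it respects Hodge structures there. Bakker~\cite{bakker} proved that the period map of a Lagrangian fibration is either constant or generically finite. It is not constant by Lemma~\ref{simple}, so the linear map $\iota$ is an isomorphism.
\end{prf}

\subsection{The proof of Theorem~\ref{main}}

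Consider the moduli space of stable sheaves on $S$ with Mukai vector $(0,H,0)$, and let $X^*$ be a fibre of its Albanese map. Since $H$ generates the N\'eron-Severi group, every curve in $|H|$ is integral. By Debarre and Yoshioka~\cite{debarre,yoshioka}, $X^*$ is a hyperk\"ahler manifold deformation equivalent to $\Kum$. It has Picard number two, and taking supports gives a Lagrangian fibration $X^*\rightarrow|H|$. The fibre over a smooth curve $C$ of genus $n+2$ is a fibre of ${\rm Pic}^{n+1}(C)\rightarrow S$. So its first homology is $\Lambda_S$, and the theta divisor of ${\rm Pic}^{n+1}(C)$ restricts to the polarization.

Let $k$ be the function field of $B$. By Proposition~\ref{base}, the generic fibres of $X$ and $X^*$ are torsors under one polarized abelian variety $(J,\theta)$ over $k$. Each carries a line bundle of class $\theta$. It remains to show that the torsors are isomorphic.

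A line bundle of class $\theta$ on a torsor defines a map from the torsor to ${\rm Pic}^\theta(J)$. This map is equivariant for the isogeny $J\rightarrow J^\vee$, whose kernel is $G$. So the two torsors have the same image in $\HH^1(k,J^\vee)$, and their difference comes from a class
$$\varepsilon\in\HH^1(k,G).$$

Let $D$ be a prime divisor in $B$, and $k_D$ the fraction field of the strict henselization at its generic point. The fibres of both $X$ and $X^*$ over that point are reduced, as in Subsection~2.2, so both torsors have points over $k_D$. The restriction of $\varepsilon$ therefore lies in the cokernel of
$$J(k_D)\rightarrow J^\vee(k_D).$$
In residue characteristic zero an isogeny is onto on the points of the identity components of the N\'eron models. The component group for $J^\vee$ is the torsion subgroup of $\Lambda^\vee/(\tau-1)\Lambda^\vee$, which is zero by Proposition~\ref{fibres}. So the cokernel vanishes, and $\varepsilon$ is unramified along $D$.

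The group $G$ is constant and $\PP^n$ is simply connected, so by purity of the branch locus $\varepsilon=0$. The two generic fibres are isomorphic, and $X$ is birational to $X^*$. Therefore $X$ is deformation equivalent to $\Kum$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{av} E.~Amerik and M.~Verbitsky, {\em Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 50} (2017), 973--993.

\bibitem{baji} B.~Baji, {\em Classification of compact hyper-K\"ahler fourfolds}, preprint (2026).

\bibitem{bakker} B.~Bakker, {\em A short proof of a conjecture of Matsushita}, Adv. Math. (2025).

\bibitem{beauville} A.~Beauville, {\em Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, Jour. Diff. Geom. {\bf 18} (1983), 755--782.

\bibitem{brylinski} J.-L.~Brylinski, {\em Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque {\bf 140--141} (1986), 3--134.

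\bibitem{debarre} O.~Debarre, {\em On the Euler characteristic of generalized Kummer varieties}, Amer. Jour. Math. {\bf 121} (1999), 577--586.

\bibitem{dhmv} O.~Debarre, D.~Huybrechts, E.~Macr\`\i, and C.~Voisin, {\em Computing Riemann-Roch polynomials and classifying hyper-K\"ahler fourfolds}, Jour. Amer. Math. Soc. {\bf 37} (2024), 151--185.

\bibitem{demo} P.~Deligne and G.~D.~Mostow, {\em Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986), 5--89.

\bibitem{dm} R.~Donagi and E.~Markman, {\em Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. {\bf 1620}, Springer, 1996, 1--119.

\bibitem{egl} G.~Ellingsrud, L.~G\"ottsche, and M.~Lehn, {\em On the cobordism class of the Hilbert scheme of a surface}, Jour. Alg. Geom. {\bf 10} (2001), 81--100.

\bibitem{em} P.~Engel and M.~Mauri, {\em Hyperk\"ahler SYZ conjecture}, preprint (2026).

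\bibitem{fwz1} J.~Fu, S.~Wang, and Z.~Zheng, {\em A linear bound for the second Betti number of hyperk\"ahler manifolds}, preprint arXiv:2611.39840 (2026).

\bibitem{fwz2} J.~Fu, S.~Wang, and Z.~Zheng, {\em Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type}, preprint arXiv:2612.04197 (2026).

\bibitem{hs} N.~Hitchin and J.~Sawon, {\em Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. Jour. {\bf 106} (2001), 599--615.

\bibitem{huybrechts} D.~Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results}, Invent. Math. {\bf 135} (1999), 63--113, and erratum, {\bf 152} (2003), 209--212; {\em The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. {\bf 326} (2003), 499--513.

\bibitem{ho} J.-M.~Hwang and K.~Oguiso, {\em Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. Jour. Math. {\bf 131} (2009), 981--1007.

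\bibitem{kaledin} D.~Kaledin, {\em Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. {\bf 600} (2006), 135--156.

\bibitem{kv} L.~Kamenova and M.~Verbitsky, {\em Lagrangian fibrations on hyperk\"ahler manifolds have no multiple fibers in codimension one}, preprint arXiv:2609.14804 (2026).

\bibitem{kanev} V.~Kanev, {\em Spectral curves and Prym-Tjurin varieties I}, in Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 151--198.

\bibitem{kim} Y.-J.~Kim, {\em Kodaira-type classification of singular fibers of some minimal abelian fibrations}, preprint (2026).

\bibitem{kos} Y.-J.~Kim, K.~Oguiso, and E.~Shinder, {\em Obstructions for codimension one multiple fibers of Lagrangian and Calabi-Yau fibrations}, preprint arXiv:2608.10102 (2026).

\bibitem{markman11} E.~Markman, {\em A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011, 257--322.

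\bibitem{markman} E.~Markman, {\em Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections}, Kyoto Jour. Math. {\bf 53} (2013), 345--403.

\bibitem{matsushita} D.~Matsushita, {\em Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. {\bf 7} (2000), 389--391; {\em Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. Jour. Math. {\bf 127} (2005), 243--259.

\bibitem{ogrady} K.~O'Grady, {\em Compact tori associated to hyperk\"ahler manifolds of Kummer type}, Int. Math. Res. Not. (2021), 12356--12419.

\bibitem{oa1} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture}, preprint, github.com/openai/math (2026).

\bibitem{oa2} OpenAI, {\em Projective-space bases of Lagrangian fibrations}, preprint, github.com/openai/math (2026).

\bibitem{rw} L.~Rozansky and E.~Witten, {\em Hyperk\"ahler geometry and invariants of three-manifolds}, Selecta Math. {\bf 3} (1997), 401--458.

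\bibitem{saito} M.~Saito, {\em Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. {\bf 26} (1990), 221--333.

\bibitem{sawon} J.~Sawon, {\em Rozansky-Witten invariants of hyperk\"ahler manifolds}, PhD thesis, University of Cambridge (1999), arXiv:math/0404360.

\bibitem{sawon08} J.~Sawon, {\em On the discriminant locus of a Lagrangian fibration}, Math. Ann. {\bf 341} (2008), 201--221.

\bibitem{varvak} E.~Varvak, {\em The Mumford-Tate group of a very general Lagrangian fiber}, preprint arXiv:2610.02481 (2026).

\bibitem{wierzba} J.~Wierzba, {\em Contractions of symplectic varieties}, Jour. Alg. Geom. {\bf 12} (2003), 507--534.

\bibitem{ww} J.~Wierzba and J.~Wi\'sniewski, {\em Small contractions of symplectic 4-folds}, Duke Math. Jour. {\bf 120} (2003), 65--95.

\bibitem{yoshioka} K.~Yoshioka, {\em Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. {\bf 321} (2001), 817--884.

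\end{thebibliography}

\end{document}
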